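\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}\newcommand{\FF}{\mathbb F}\newcommand{\Af}{\mathbb A}
\newcommand{\bH}{\mathbf H}\newcommand{\fU}{\mathfrak U}\newcommand{\fV}{\mathfrak V}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}\newcommand{\cZ}{\mathcal Z}\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{im}\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}[section]
\newtheorem{maintheorem}[thm]{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
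\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Hua's inequality in several variables]{Proof of Hua's inequality for exponential sums in several variables, for all moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\in\ZZ[x_1,\ldots,x_n]$ have degree $d\ge2$, and let $s$ be the dimension of the critical locus of its leading form. We prove that the normalised exponential sum of $f$ modulo any $N$ is at most $CN^{-(n-s)/d}$, where $C$ depends only on the leading form. This is the Cluckers--Nguyen form of Igusa's conjecture with $\varepsilon=0$. For prime powers we give a bound whose constant depends only on $n$ and $d$.
\end{abstract}
\maketitle

\section{Introduction}

Let $f\in\ZZ[x_1,\ldots,x_n]$ be a polynomial of degree $d\ge2$, with leading form $f_d$. For $N\ge1$ we put
\[
E_N(f):=\frac1{N^n}\sum_{x\in(\ZZ/N\ZZ)^n}\exp\Big(\frac{2\pi if(x)}{N}\Big).
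\]
For a prime $p$ we write $E_{m,p}(f):=E_{p^m}(f)$. For $y\in\ZZ^n$, the local sum $E^y_{m,p}(f)$ is the part of this sum with $x\equiv y\bmod p$.

Igusa's conjecture \cite{Ig} and its variants in \cite{DS,CV} ask for bounds of the shape $Cm^{n-1}p^{-m\sigma}$, with $C$ independent of $p$ and of $m\ge2$. Let $a(f)$ be the least log-canonical threshold of a fibre of $f$. Chambille and Nguyen \cite{ChN} obtained $\sigma=\min\{a(f),\frac12\}$, and Cluckers, Musta\c t\u a and Nguyen \cite{CMN} obtained $\sigma=a(f)$. These exponents never exceed $1$.

Much faster decay is expected in many variables. Let $s$, resp.\ $s_p$, be the dimension of the affine variety $\nabla f_d=0$ over $\CC$, resp.\ over $\overline\FF_p$.

\begin{conj}[Cluckers--Nguyen \cite{CN}]\label{conj}
For every $\varepsilon>0$ one has $|E_N(bf)|\le C_{f,\varepsilon}N^{-(n-s)/d+\varepsilon}$ for all $N$ and all $b$ prime to $N$.
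\end{conj}

Birch \cite{Bi} had the exponent $(n-s)/(2^{d-1}(d-1))$ for forms, and Nguyen \cite{N1} reached $(n-s)/(2(d-1))$. Bounds in terms of oscillation indices are given in \cite{N2}. The survey \cite{Cl2} lists the conjecture as open even for a fixed prime and $s=0$.

In \cite[\S1.2]{CN} three sharper questions are raised. Can one take $\varepsilon=0$? Can the constant depend only on $f_d$? Can it depend only on $n$ and $d$, once finitely many primes are excluded? For $n=1$ this is Hua's inequality \cite{Hua}. We answer all three questions affirmatively.

\begin{maintheorem}\label{A}
Let $n\ge1$ and $d\ge2$. There exist $C$ and $p_0$, depending only on $n$ and $d$, such that for all $f\in\ZZ[x_1,\ldots,x_n]$ of degree $d$, all primes $p$, all $m\ge1$ and all $y\in\ZZ^n$,
\[
|E_{m,p}(f)|\le Cp^{-m(n-s_p)/d}\qquad\text{and}\qquad|E^y_{m,p}(f)|\le Cp^{-m(n-s_p)/d}.
\]
For $p>p_0$ both bounds hold with $C=1$.
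\end{maintheorem}

\begin{maintheorem}\label{B}
Let $f\in\ZZ[x_1,\ldots,x_n]$ have degree $d\ge2$. There exists $C$, depending only on $f_d$, such that for all $N\ge1$ and all $b$ prime to $N$,
\[
|E_N(bf)|\le CN^{-(n-s)/d}.
\]
If $s_p=s$ for all $p\mid N$, then $C$ can be chosen depending only on $n$ and $d$.
\end{maintheorem}

\begin{remark}
The bounds are optimal: for $f=x_1^d+\dots+x_{n-s}^d$ and $N=p^{kd}$ with $p\nmid d$, one has $E_N(f)=N^{-(n-s)/d}$. For an individual $f$ the true exponent can be larger, and \cite{CN} asks whether the minimal exponent is admissible. We do not prove that statement. Our constants are not explicit.
\end{remark}

In Section~\ref{s2} we attach cohomology groups to a congruence. In Section~\ref{s3} we bound these groups over the Witt vectors, for an arbitrary prime, by the same groups over $\CC[[t]]$. For this we let a point of characteristic zero collide with the point $p=0$, in the family used by Fargues and Scholze \cite{FS}. In Section~\ref{s4} we use Smith theory to prove a sharp vanishing theorem over $\CC[[t]]$ and to determine its extremal case. The extremal case is what removes $\varepsilon$. Section~\ref{s5} contains the proofs of the main theorems.

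Several ideas come from earlier work. The strata of jet spaces and their cohomology are those of \cite{ELM,BFLN}. A product on the cohomology of loop spaces, defined by colliding points and adding contact orders in its leading term, appears in \cite{Bu}. Our use of Smith theory is modelled on \cite{Se,Lo}. Passing from finitely many $m$ to all $m$ by linear algebra is the strategy of \cite[\S3]{ChN}.

\section{Jets and resolutions of singularities}\label{s2}

\subsection{The cohomology of a congruence}
Fix a prime $\ell\ne p$, and put $\Lambda=\FF_\ell$ and $\FF=\overline\FF_p$. Cohomology has coefficients in $\Lambda$, and we omit Tate twists. Let $R$ be $\CC[[t]]$, $\FF[[t]]$ or $W(\FF)$, with $t=p$ in the last case.

For $X$ smooth over $R$, let $X_N$ be the jet scheme (or perfect Greenberg scheme) with points $X(R/t^N)$. Let $B\subset X(R)$ be a locally closed cylinder, that is, the preimage of a locally closed $B_N\subset X_N$. We put
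\[
\bH^i(B):=H_c^{2\dim X_N-i}(B_N)^\vee .
\]
This does not depend on $N$, and it vanishes for $i<2\operatorname{codim}B$. It is covariant for closed embeddings and contravariant for open embeddings.

For a function $g$ on $X$, let $Z_m=Z_m(g)=\{\ord g\ge m\}$. Inside $Z_{m-1}$, the set $Z_m$ is the zero locus of $w=g/t^{m-1}\bmod t$. The boundary of the Kummer class of $w$ is a morphism $\Lambda_{Z_m}\to\Lambda_{Z_{m-1}}[2]$. Its cone gives groups $V^i_m(g,B)$ with an exact sequence
\begin{equation}\label{les}
\bH^{i-2}(B\cap Z_{m-1})\xrightarrow{G}\bH^i(B\cap Z_m)\to V_m^i(g,B)\to\bH^{i-1}(B\cap Z_{m-1})\xrightarrow{G}\cdots
\end{equation}
We set $V_0^i(g,B)=\bH^i(B)$, and we omit $B$ if $B=X(R)$. Let $\delta_m(g)$ be the least $i$ with $V^i_m(g)\ne0$, or $\infty$ if there is none.

Suppose that the data are defined over $\ZZ_p$ or $\FF_q[[t]]$, with residue field $\FF_q$. The cone also exists with $\ZZ_\ell$-coefficients. So the trace formula and Deligne's bound on weights \cite{De} give, for $m\ge1$,
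\begin{equation}\label{count}
\big|\vol(B\cap Z_m)-q^{-1}\vol(B\cap Z_{m-1})\big|\le\sum_i q^{-i/2}\dim V^i_m(g,B).
\end{equation}

\subsection{One-parameter families}\label{setup}
We treat two cases together.
\begin{itemize}
\item The \emph{arithmetic case}: $D=R=W(\FF)$ and $K=D[1/p]$. We fix an isomorphism $\overline K\cong\CC$.
\item The \emph{geometric case}: $D=K=\CC$ and $R=\CC[[t]]$.
\end{itemize}
Let $g\in D[x_1,\ldots,x_n,u]$ be non-zero, let $\Delta\in D[u]$ satisfy $\Delta(0)=1$, and let $X\subset\Af^{n+1}_D$ be the open set $\Delta\neq0$. We put
\[
Z_{m,e}=Z_m\cap\{\ord u=e\},\qquad V^i_{m,e}(R)=V_m^{i+2e}(g,\{\ord u=e\}).
\]
The groups $V^i_{m,e}(\CC[[t]])$ are defined in both cases. The following theorem will be proved in Section~\ref{s3}.

\begin{thm}\label{T}
There is a finite list of finitely generated commutative monoids $\Gamma$, each with a homomorphism $\omega:\Gamma\to\NN^2\times\ZZ$ and a vector $\omega_\Gamma\in\ZZ^3$, such that:
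\begin{enumerate}
\item[(a)] $\dim V^i_{m,e}(R)\le\sum_\Gamma\#\{\gamma\in\Gamma\mid\omega_\Gamma+\omega(\gamma)=(m,e,i)\}$ for $m\ge1$;
\item[(b)] $\#\{\gamma\in\Gamma\mid\omega(\gamma)=(m,e,i)\}\le\dim V^i_{m,e}(\CC[[t]])$ for each $\Gamma$ and $m\ge0$.
\end{enumerate}
\end{thm}

\subsection{A tree of models}\label{tree}
We first deal with bad reduction, so let $D=W(\FF)$. Let $\fU$ be flat and of finite type over $D$, and let $S$ be a smooth connected closed subvariety of its special fibre. To \emph{split} $\fU$ along $S$ is to replace it by $\fU\setminus S$ and the dilatation $\fU_S=\operatorname{Spec}\mathcal O_\fU[I_S/p]$. Both pieces have generic fibre $\fU_K$, and both are smooth if $\fU$ is. Every $D$-point of $\fU$ lifts to exactly one of them.

A \emph{subdivision} is the result of finitely many splittings. Any closed subset of the special fibre can be split off, by stratifying it.

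\begin{lem}\label{neron}
Let $\fU$ be smooth and quasi-projective over $D$.
\begin{enumerate}
\item If $Y\subset\fU_K$ is smooth and closed, then in each piece of some subdivision the closure $\overline Y$ is smooth over $D$.
\item If $E_1,\ldots,E_r\subset\fU_K$ are smooth divisors with normal crossings, then in each piece of some subdivision their closures $\cE_j$ have simple normal crossings relative to $D$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) N\'eron's smoothening process \cite[\S3.4, Theorem~2]{BLR} cuts $\overline Y$ into smooth pieces in finitely many steps. Each step is a splitting, or the deletion of a closed subset of the special fibre through which no $D$-point passes.

We perform the same splittings on $\fU$; the closure of $Y$ in $\fU_S$ is $\overline Y_S$. Instead of deleting a subset, we split it off. This creates pieces in which $\overline Y$ has no $D$-point. By Greenberg's theorem \cite{Gr}, the order of $I_{\overline Y}$ is bounded on the $D$-points of such a piece. Splitting off the special fibre of $\overline Y$ lowers the bound by one. When the bound is $0$, this special fibre is empty, since all $\FF$-points of a smooth piece lift.

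(2) We use induction on $r$. By (1) we may assume that $\cE_r$ is smooth. We subdivide $\cE_r$ for the divisors $E_j\cap E_r$, and perform the same splittings on $\fU$. Let $h_j$ be a local equation of $\cE_j$. Then $h_j\equiv p^{b_j}\tilde h_j\bmod h_r$, where the $\tilde h_j$ define relative normal crossings on $\cE_r$ and the $b_j$ are bounded.

Now split $c>\max b_j$ times along the special fibre of $\cE_r$. In the innermost pieces $h_r/p^c$ is a new coordinate and $h_j/p^{b_j}\equiv\tilde h_j\bmod p$, so we are done there. In the other pieces $\cE_r$ misses the special fibre, and the induction hypothesis applies.
\end{proof}

Return to the setting of \S\ref{setup}. Choose an embedded resolution of $ug=0$ in $X_K$, by blow-ups with smooth irreducible centres lying over $ug=0$. Let $E_1,\ldots,E_r$ be the components of the total transform. After blowing up the strata, we may assume that all their non-empty intersections are irreducible.

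In the arithmetic case we build a finite tree of smooth $D$-schemes with root $X$. For each centre in turn we subdivide as in Lemma~\ref{neron}(1), and blow up its closure in each piece. Then we apply Lemma~\ref{neron}(2), separate the components of the special fibres, and discard pieces with empty special fibre. In the geometric case the tree is just the chain of blow-ups. In both cases we end each branch with the trivial blow-ups of $\cE_1,\ldots,\cE_r$.

We lift a point of $X(R)$ along the tree. At a splitting we record $0$ if it goes to $\fU\setminus S$ and $1$ otherwise. At a blow-up we record the order of the ideal of the centre, and we stop if this is $\infty$. The resulting sequence is the \emph{type} of the point. Types are ordered lexicographically.

For a leaf $\fU$ and $k\in\NN^r$, the \emph{stratum} $S(\fU,k)$ consists of the points that lift to $\fU$ with contact order $k_j$ along $\cE_j$. It is the set of all points of one type. We let $F(\fU,k)$ be the set of points of at least that type. Over a discrete valuation ring containing $K$ only the blow-ups matter, and we write $S'(k)$ and $F'(k)$.

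On a leaf, the ideals of the centres, of $g$ and of $u$ are monomials in $p$ and the ideals of the $\cE_j$. So their orders on $S(\fU,k)$ are affine functions of $k$, whose linear parts are their orders on $S'(k)$. We denote the linear parts for $g$ and $u$ by $N(k)$ and $e(k)$.

\begin{remark}\label{tail}
The set $\{\ord(ug)<c\}$ is a finite union of strata, and the codimension of its complement tends to infinity with $c$. Indeed, after a linear change of coordinates, $ug$ has a constant leading coefficient $b$ in the first variable, say in degree $d'$. Once the other variables are fixed, $\ord(ug)\ge c$ confines the first one to at most $d'$ classes modulo $t^{\lceil(c-\ord b)/d'\rceil}$.
\end{remark}

\section{The comparison theorem by perfectoid geometry}\label{s3}

We use Scholze's \'etale cohomology of diamonds \cite{Sch}, namely the functor $R\pi_!$ with base change, excision and the K\"unneth formula. We also use that $R\pi_!$ commutes with the functor $Y\mapsto Y^\diamondsuit$, for separated morphisms of finite type between schemes of characteristic $p$, or between schemes of finite type over $W(\FF)$ \cite[\S27]{Sch}. In the geometric case we choose any $p\ne\ell$, and identify $\CC$ with an algebraic closure of $W(\FF)[1/p]$.

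\subsection{Three families of rings}
Let $\mathbf C\supset\FF$ be an algebraically closed perfectoid field with pseudo-uniformiser $\varpi$. Let $T$ be a perfectoid closed disc over $\mathbf C$, with coordinate $z$. We define sheaves of $D$-algebras $A$ with sections $t_0,t_1$. On an affinoid perfectoid $\operatorname{Spa}(L,L^+)$ over $T$, the ring $A$ is the $t_0t_1$-adic completion of one of the following.
\begin{enumerate}
\item[(A1)] $W(L^+)[1/[\varpi]]$, with $t_0=p$ and $t_1=p-[z]$, where $|z|\le|\varpi|$.
\item[(A2)] $L^\sharp[t]$, with $t_0=t$ and $t_1=t-z^\sharp$, where $|z|\le1$.
\item[(A3)] $B^+_{\rm dR}(L^\sharp)[t]/([z]t-\xi)$, with $t_0=t_1=t$, where $|z|\le1$.
\end{enumerate}
In (A2) and (A3), the untilt $L^\sharp$ is taken over a fixed untilt $\mathbf C^\sharp$ of characteristic zero, defined by $\xi$. In each case $t_0$ and $t_1$ are non-zero-divisors, and $A/t_0$ and $A/t_1$ are untilts of $L$.

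We use (A1) in the arithmetic case and (A2) in the geometric case. At $z=0$ we have $t_0=t_1$, and $A$ gives the jets over $R$. At $z\in\mathbf C^\times$ the element $t_0-t_1$ is a unit, so $A$ is a product of two factors. The first again gives the jets over $R$. We call the second the \emph{auxiliary ring}. It is $B^+_{\rm dR}(L^\sharp)$ for (A1), and $L^\sharp[[t_1]]$ for (A2). The family (A3) joins $L^\sharp[[t]]$, at $z=0$, to $B^+_{\rm dR}(L^\sharp)$, at $z=1$.

Let $\Pi$ be a monomial in $t_0,t_1$, and let $\fU$ be smooth and quasi-projective over $D[t_0,t_1]$. We write $\fU_\Pi$ for the v-sheaf $\fU(A/\Pi)$ over $T$; compare \cite[\S VI.1]{FS}. All projections to $T$ are denoted by $\pi$. For a monomial $\epsilon$ and an ideal $I$, the condition $I(x)\subset\epsilon A$ is closed, being given by the successive vanishing of functions on untilts. Inside it, the condition $I(x)=\epsilon A$ is open.

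Call a map \emph{elementary} if its pullback to each affinoid perfectoid space is the diamond of a smooth separated scheme over $A/t_0$ or $A/t_1$, and these schemes are compatible with base change. By the comparison with schemes, an elementary map $h$ of relative dimension $c$ has a trace $Rh_!\Lambda\to\Lambda[-2c]$. It is given by a map of sheaves $R^{2c}h_!\Lambda\to\Lambda$, so it glues, and it commutes with base change. It is an isomorphism if the schemes are bundles of affine spaces. A composite of such bundles will be called an \emph{affine tower}.

\begin{lem}\label{elem}
\begin{enumerate}
\item For $a\in\{0,1\}$, the map $\fU_{\Pi t_a}\to\fU_\Pi$ is elementary. It is a bundle of affine spaces wherever $\Pi\equiv0\bmod t_a$.
\item For a splitting and $t_0^2t_1\mid\Pi$, the map $(\fU_S)_\Pi\to\{x\in\fU_\Pi\mid x\bmod t_0\in S\}$ is an affine tower. Its dimension is the codimension of $S$ in the special fibre.
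\item Let $\fU'\to\fU$ be the blow-up of a smooth centre of codimension $c$ with ideal $I$, and let $\epsilon^2t_0t_1\mid\Pi$. Over the locus $I(x)=\epsilon A$, the map $\fU'_\Pi\to\fU_\Pi$ is an affine tower of dimension $(c-1)\deg\epsilon$.
\end{enumerate}
In (2) and (3), the point $x$ determines its lift modulo $\Pi/t_0$, resp.\ $\Pi/\epsilon$.
\end{lem}

\begin{proof}
(1) Let $I_x$ be the ideal of a point $x\in\fU(A/\Pi)$. The lifts of $x$ are the $A/t_a$-points of the smooth scheme $\operatorname{Spec}\mathcal O_\fU[I_x/\Pi]$. This can be checked Zariski locally. If $\fU$ is given by equations $h=0$ and $\tilde x$ lifts the coordinates of $x$, the lifts are the $\tilde x+\Pi v$ with $h(\tilde x+\Pi v)/\Pi\equiv0\bmod t_a$. These equations have a Jacobian of full rank, and they are affine if $\Pi\equiv0\bmod t_a$.

(2) Let $x_1,\ldots,x_c$ be local equations of $S$. A lift is a choice of the quotients $x_j/t_0$, which are determined exactly modulo $\Pi/t_0$.

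(3) Let $x_1,\ldots,x_c$ generate $I$ locally. A lift of $x$ is the same as a lift to $\mathbb P^{c-1}(A/\Pi)$ of the point $[x_1/\epsilon:\dots:x_c/\epsilon]$, which is defined modulo $\Pi/\epsilon$. Lifting one factor of $\epsilon$ at a time gives torsors under vector bundles of rank $c-1$.
\end{proof}

\subsection{Strata in families}
From now on $\Pi=(t_0t_1)^N$, where $N$ is large enough for the finitely many conditions under discussion. The next lemma says that contact orders add up in a collision.

\begin{lem}\label{strata}
Let $S(\fU,k)\ne\emptyset$ and $\supp k'\subset\supp k$. For \textup{(A1)} or \textup{(A2)} there are a closed $\cF\subset X_\Pi$, an open $\cS\subset\cF$, and a morphism $\tr$ from $R\pi_!\Lambda_\cS$ to a constant complex on $T$, with the following fibres.
\begin{enumerate}
\item At $z=0$ we have $\cF=F(\fU,k+k')$ and $\cS=S(\fU,k+k')$, and $\tr$ is an isomorphism.
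\item At $z\ne0$ we have $\cF\supset F(\fU,k)\times F'(k')$ and $\cS=S(\fU,k)\times S'(k')$. Moreover $\tr$ is the tensor product of an isomorphism and a non-zero functional on the top cohomology of $S'(k')$, which is one-dimensional.
\end{enumerate}
\end{lem}

\begin{proof}
We follow the branch leading to $\fU$ and impose conditions on the successive lifts. At a splitting we impose the closed condition $x\bmod t_0\in S$, or its open complement, as the branch dictates. At a blow-up, let $b$ and $b'$ be the orders of the ideal $I$ on $S(\fU,k)$ and $S'(k')$. We impose first $I(x)\subset t_0^bt_1^{b'}A$, and then equality. By the last sentence of Lemma~\ref{elem}, these are conditions on $X_\Pi$.

Let $\cS$ be the set where all conditions hold. Let $\cF$ be the union of $\cS$ and the set where the first condition to fail is an open one. By descending induction along the branch, $\cF$ is closed and $\cS$ is open in it. The descriptions of their fibres follow from the definition of the lexicographic order.

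Let $\mathfrak T\to\fU$ be the torus bundle that trivialises all $\mathcal O(\cE_j)$. The canonical sections give a map $\mathfrak T\to\Af^r$, which is smooth because the crossings are normal. Let $\fV$ be its fibre over $(t_0^{k_j}t_1^{k_j'})_j$. Then $\fV_\Pi\to\cS$ is an affine tower. This follows from Lemma~\ref{elem}, because the $j$-th trivialisation is determined exactly modulo $\Pi/t_0^{k_j}t_1^{k'_j}$. The dimension of the tower has the form $c_\fU+\nu(k+k')$, where $\nu$ is linear and independent of $\fU$.

Since $\supp k'\subset\supp k$, the reduction of $\fV$ modulo $t_0$ is a constant smooth variety $W$, which depends only on $\fU$ and $\supp k$. By Lemma~\ref{elem}(1), the map $\fV_\Pi\to\fV_{t_0}=W^\diamondsuit\times T$ is a composite of elementary maps. The traces of
\[
\cS\longleftarrow\fV_\Pi\longrightarrow W^\diamondsuit\times T
\]
define $\tr$, with values in a shift of $R\Gamma_c(W)$.

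At $z=0$ both maps are affine towers. At $z\ne0$ the diagram is a product of two diagrams. In the first, both maps are affine towers. In the second, one space is an affine tower both over $S'(k')$ and over a torus bundle on an open part of $\bigcap_{j\in\supp k'}E_j$, and the torus bundle is mapped to a point. This intersection is irreducible and smooth. It has a $K$-point by Hensel's lemma, as $S(\fU,k)\neq\emptyset$. So it is geometrically irreducible, which gives (2).
\end{proof}

At $z=0$ the argument applies equally to schemes. So $F(\fU,k)$ is a closed cylinder, $S(\fU,k)$ is open in it, and
\begin{equation}\label{W}
\bH^{i+2c_\fU+2\nu(k)}(S(\fU,k))\cong H^i(W).
\end{equation}
We mark objects over the auxiliary ring with a prime.

\begin{lem}\label{aux}
The groups $V^i_{j,e}$ of the auxiliary ring have the same dimensions as those of $\CC[[t]]$. For $k'$ as above and $0\le j\le N(k')$, there is a class
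\[
\theta_{k',j}\in\bH^{2\nu(k')}\big(F'(k')\cap Z'_{j,e(k')}\big)
\]
whose restriction to $S'(k')$ is non-zero.
\end{lem}

\begin{proof}
For $L^\sharp[[t]]$ the first statement is the comparison with schemes, and for $\theta_{k',j}$ we take the fundamental class of the closure of $S'(k')$. To pass to $B_{\rm dR}^+$ we use (A3). Since $T$ is connected, it suffices to show that the sheaves $R^i\pi_!\Lambda_B$ are locally constant of finite rank, for the sets $B$ in the statement. Then all maps between them have constant rank.

For a stratum, the construction of Lemma~\ref{strata} with $t_0=t_1$ involves only affine towers. So its cohomology is constant. By excision the claim holds for $B\cap\{\ord(ug)<c\}$. The rest of $B$ does not affect a given $\bH^i$ when $c$ is large. This follows from the description in Remark~\ref{tail}, since $R\pi_!$ has cohomological dimension $2$ for an affine line \cite[\S5]{Hub}.
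\end{proof}

\subsection{Proof of Theorem \ref{T}}
Put $M_{m,e}=\bH^*(Z_{m,e})$, over $R$. An element of the stalk of a sheaf at $0\in T$ extends to a small disc, uniquely after shrinking. For a family $\cZ$ and small $z\ne0$, this gives a specialisation map $H_c^*(\cZ_0)\to H^*_c(\cZ_z)$. It commutes with any given morphism of complexes, once $z$ is small enough. We apply this to
\[
\cZ=\{g\in t_0^mt_1^jA,\ u\in t_0^et_1^{e'}A^\times\},
\]
whose fibres are $\cZ_0=Z_{m+j,e+e'}$ and $\cZ_z=Z_{m,e}\times Z'_{j,e'}$. By duality we get a product
\[
M_{m,e}\otimes M'_{j,e'}\to M_{m+j,e+e'},\qquad x\otimes\theta\mapsto x\cdot\theta .
\]
It may depend on $z$. Each argument below involves finitely many groups, so a single small $z$ serves for it. The product has two properties.

First, reduce $g/t_0^mt_1^j$ modulo $t_0$ and modulo $t_1$. The two functions agree at $z=0$. At $z\ne0$ their Kummer classes induce $G\otimes1$ and $1\otimes G$. Hence
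\begin{equation}\label{G}
(Gx)\cdot\theta=G(x\cdot\theta)=x\cdot(G\theta).
\end{equation}

Second, let $x$ come from a class on $F(\fU,k)\cap Z_{m,e}$, with restriction $\bar x$ to $S(\fU,k)\subset Z_{m,e}$. Apply specialisation to $\cZ\supset\cZ\cap\cF\supset\cS$. We find that $x\cdot\theta_{k',j}$ comes from a class on $F(\fU,k+k')\cap\cZ_0$, whose restriction to $S(\fU,k+k')$ is a linear function $\iota(\bar x)$. Since $\tr$ commutes with specialisation, Lemma~\ref{strata} shows that
\begin{equation}\label{iota}
\iota:\bH^i(S(\fU,k))\to\bH^{i+2\nu(k')}(S(\fU,k+k'))\quad\text{is bijective.}
\end{equation}

Let $(P',P)$ be one of the pairs $(0,\ker G)$ and $(\im G,M)$ of graded subspaces of $M=\bigoplus M_{m,e}$. By \eqref{G}, both $P$ and $P'$ are stable under the product, and $P\cdot\im G\subset P'$. By \eqref{les} it suffices to bound $P/P'$.

Suppose that $\emptyset\ne S(\fU,k)\subset Z_{m,e}$. Let $\ini_{\fU,k,m}P\subset\bH^*(S(\fU,k))$ consist of the restrictions of those classes on $F(\fU,k)\cap Z_{m,e}$ whose image lies in $P$. We filter $M_{m,e}$ by type. By Remark~\ref{tail}, in a given degree this filtration jumps only at finitely many strata. So in each degree
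\begin{equation}\label{sum}
\dim(P/P')_{m,e}=\sum_{\fU,k}\big(\dim\ini_{\fU,k,m}P-\dim\ini_{\fU,k,m}P'\big).
\end{equation}

Fix $\fU$, a support $I$, and a degree of $H^*(W)$ in \eqref{W}. The set of indices $(k,m)$ with $\supp k=I$ is a finite union of translates of the finitely generated monoid
\[
\Gamma_I=\{(k',j)\mid\supp k'\subset I,\ 0\le j\le N(k')\}.
\]
On this set $\dim\ini P$ and $\dim\ini P'$ are bounded by \eqref{W}. By \eqref{iota} they do not decrease under translation by $\Gamma_I$. By Dickson's lemma, a bounded non-decreasing function $\NN^b\to\NN$ is unchanged if all coordinates are truncated at some fixed bound. So the index set is covered by finitely many sets $\kappa+\Gamma$ on which both dimensions are constant, with $\Gamma\subset\Gamma_I$ a finitely generated submonoid.

We list each $\Gamma$ as many times as the difference of the two dimensions, and put
\[
\omega(k',j)=(j,\ e(k'),\ 2\nu(k')-2e(k')).
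\]
Then \eqref{sum} gives (a).

For (b), take a listed $\kappa+\Gamma$. Choose $x\in P$ with $\bar x\in\ini_\kappa P\setminus\ini_\kappa P'$. For $\gamma\in\Gamma$, the map $\iota$ sends $\ini_\kappa P'$ onto $\ini_{\kappa+\gamma}P'$, since their dimensions agree. Hence $\iota(\bar x)\notin\ini_{\kappa+\gamma}P'$.

Suppose that $\sum c_\gamma\theta_\gamma\in\im G$, for distinct $\gamma\in\Gamma$ with the same $\omega(\gamma)$ and non-zero $c_\gamma$. Then $\sum c_\gamma\,x\cdot\theta_\gamma\in P'$. The strata indexed by the $\kappa+\gamma$ are distinct. On the one of least type only one term has non-zero restriction, so $\iota(\bar x)\in\ini_{\kappa+\gamma}P'$ for that $\gamma$. This is a contradiction. Thus the $\theta_\gamma$ with given $\omega(\gamma)$ are linearly independent in $\operatorname{coker}G$, and (b) follows from Lemma~\ref{aux}.\qed

\section{The vanishing theorem by Smith theory}\label{s4}

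In this section $d\ge3$, $\beta=n/d$, and $\ell=ad+1$ is a prime. Let $\Omega$ be a point, or a Zariski open subset of $\CC$ with coordinate $\lambda$. We call $g\in\mathcal O(\Omega)[t][x_1,\ldots,x_n]$ \emph{admissible} if it has degree $d$ in $x$, and its part of degree $d$ is a non-singular form at $t=0$, for every $\lambda$. We view $g$ as a function on $\Af^n\times\Omega$ over $\CC[[t]]$. The polynomial $g^+:=t^dg(x/t,\lambda,t)$ is again admissible.

For $m\ge1$, let $\cP_m(g)$ be the set of jets $(x,\lambda,y)$ of $\Af^n\times\Omega\times\mathbb G_m$ modulo $t^m$ for which the coefficient of $t^{m-1}$ in $yg$ has real part $\ge0$. We define $\bH^i(\cP_m(g))$ as before, using singular cohomology.

\begin{lem}\label{half}
Let $g$ be admissible and $m\ge1$.
\begin{enumerate}
\item $V_m^i(g)\cong\bH^i(\cP_m(g))$.
\item If $m\ge2$, then $V_m^i(g)\cong V^i_m(g,B)$, where $B$ is given by $\nabla_xg\equiv0\bmod t$.
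\item If $m>d$, then $V^i_m(g^+)\cong V_{m-d}^{i-2n}(g)$.
\item If $\Omega$ is a point, then $\delta_1(g^+)\ge n$, and $\delta_m(g^+)\ge2n$ for $m\ge2$.
\end{enumerate}
\end{lem}

\begin{proof}
A closed real half-space has no cohomology with compact supports. So pushing forward along the coefficients $y_1,\ldots,y_{m-1}$ of $y$ restricts us to $Z_{m-1}$, where the condition becomes $\re(y_0w)\ge0$.

Next push forward along $y_0\in\CC^\times$. Comparing with $y_0\in\CC$ and $y_0=0$, we get the pullback by $w$ of the shifted cone of a morphism $\Lambda_{\{0\}}[-2]\to\Lambda_\CC$. Pushing forward along $w$ first shows that this cone has no cohomology with compact supports. So the morphism is a non-zero multiple of the class of the point. This proves (1), also over any locally closed cylinder.

Outside $B$, the coefficient of $t^{m-1}$ in $yg$ is a non-constant affine function of the last coefficients of $x$, which gives (2). For $g^+$ the set $B$ is $\{x\equiv0\bmod t\}$. This gives (3) and the second part of (4).

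Finally, $\cP_1(g^+)$ is a fibre bundle over $y_0\in\CC^\times$. The groups $\bH^*$ of its fibre are those of the pair formed by $\CC^n$ and the Milnor fibre of a non-singular form. They are concentrated in degree $n$.
\end{proof}

For the next lemma we let $\ell$ copies of the jet space collide symmetrically. At the centre of symmetry we allow $x$ a pole of order $a$. Because $ad<\ell$, this does not change the fixed points.

\begin{lem}\label{smith}
Let $g$ be admissible, $m\ge1$, $m'=\ell(m-1)+1$ and $g'=g(x,\lambda,t^\ell)$. Then
\begin{equation}\label{gain}
\delta_{m'}(g')-2\beta m'\le\ell\,\big(\delta_m(g)-2\beta m\big).
\end{equation}
If equality holds and both sides are finite, then $\delta_m(g^+)\le\delta_m(g)$.
\end{lem}

\begin{proof}
We may assume that $\delta_m(g)<\infty$. For real $0\le v\le r\le1$, put $Q=\tau^\ell-r^\ell$ and $b=\tau^{a-1}(\tau-v)$. On the points $(z,\lambda,y)$ of $\Af^n\times\Omega\times\mathbb G_m$ over $\CC[\tau]/Q^m$, consider
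\[
\Phi=\sum_{Q=0}\operatorname{Res}\ y\,b^dg(z/b,\lambda,Q)\,\frac{d\tau}{Q^m}.
\]
The sets $\cP_{r,v}=\{\re\Phi\ge0\}$ form a semi-algebraic family over the triangle. We describe its fibres.

For $r>0$ we use $t=Q$ as a local parameter at each root of $Q$, and absorb units in $z$ and $y$. Then $\Phi$ becomes a sum of $\ell$ functions $\Phi_j$ in separate variables. For $v<r$, each $\Phi_j$ is the function defining $\cP_m(g)$, so the family is trivial over $\{v<r\}$. For $v=r$, one of them is replaced by the function defining $\cP_m(g^+)$.

In both cases, restriction to the closed subset $\prod_j\{\re\Phi_j\ge0\}$ is an isomorphism on $H_c^*$. Indeed, scaling $y$ trivialises $\re\Phi_j$ over each open half-line. For two summands, the complement of the product is therefore a trivial bundle over each of two half-open sectors. The general case follows by induction.

For $r=0$ the fibre is $\cP_{\ell m}$ of the polynomial obtained from $g'$ by applying $+$ exactly $a$ times. Since $\ell m-ad=m'$, Lemma~\ref{half}(3) shows that its least degree is $2na+\delta_{m'}(g')$.

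On the edge $v=0$, the group $\mu_\ell$ acts on $(z/b,\lambda,y)$ by $\tau\mapsto\zeta\tau$. It preserves $\Phi$, because $b^d\,d\tau=dQ/\ell$. For $r>0$ it permutes the $\ell$ factors cyclically. The fixed points are those for which $z/\tau^a$, $\lambda$ and $y$ are polynomials in $Q$. So the fixed locus is the \emph{constant} family $\cP_m(g)\times[0,1]$.

Let $H=H_c^h(\cP_m(g))$ be the top non-zero cohomology group. Specialisation, restriction and truncation give a morphism in $D^b(\Lambda[\mu_\ell])$,
\[
\rho:\ R\Gamma_c(\cP_{0,0})\to R\Gamma_c(\cP_{r,0})\to R\Gamma_c(\cP_m(g))^{\otimes\ell}\to H^{\otimes\ell}[-\ell h].
\]
By Smith's localisation theorem, restriction to the fixed locus is an isomorphism on Tate cohomology. Hence so are the first two arrows. The third arrow is split surjective, and $H^{\otimes\ell}$ has non-zero Tate cohomology. Therefore $\rho\ne0$, and $H_c^i(\cP_{0,0})\neq0$ for some $i\ge\ell h$. This says that $2na+\delta_{m'}(g')\le\ell\delta_m(g)$, which is \eqref{gain}.

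If equality holds, then $\cP_{0,0}$ has no cohomology above degree $\ell h$. So $\rho$ is non-zero on $H_c^{\ell h}$. Take a class with non-zero image, and extend it to a section of $R^{\ell h}\pi_!\Lambda$ over $\{r<\epsilon\}$. Suppose that $\delta_m(g^+)>\delta_m(g)$. By the K\"unneth formula the stalks on the edge $v=r>0$ vanish, so the section vanishes near that edge. As the sheaf is constant on $\{v<r<\epsilon\}$, the section also vanishes on the edge $v=0$, $r>0$. This is a contradiction.
\end{proof}

We now combine this with Theorem~\ref{T} in the geometric case. We call a pair $(g,\Delta)$ from \S\ref{setup} \emph{admissible} if $g$ has degree $d$ in $x$, and its leading form in $x$ is non-singular for every $u\in\CC$ with $\Delta(u)\neq0$.

\begin{prop}\label{van}
If $(g,\Delta)$ is admissible, then $V^i_{m,e}(\CC[[t]])=0$ for $i<2\beta m$.
\end{prop}

\begin{proof}
This is clear for $m=0$. Writing $u=\lambda t^e$, we see that $V^i_{m,e}$ is the group $V_m^i$ of the admissible polynomial $g(x,\lambda t^e)$. Here $\Omega=\CC^\times$ if $e>0$, and $\Omega=\{\lambda\Delta(\lambda)\neq0\}$ if $e=0$. Let $\delta_{m,e}$ be its least degree, and put $m_k=\ell^k(m-1)+1$. Iterating \eqref{gain} gives
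\begin{equation}\label{iter}
\delta_{m_k,\ell^ke}-2\beta m_k\le\ell^k(\delta_{m,e}-2\beta m).
\end{equation}

Consider the values $(m,e,i)$ of $\omega$ on finite sets of generators of the monoids in Theorem~\ref{T}. By (b), they satisfy $i\ge0$. Let $\sigma$ be the minimum of $\beta$ and of the ratios $i/2m$ with $m\ge1$. By (a), there is a $C$ with $\delta_{m,e}\ge2\sigma m-C$ for all $m,e$. Dividing \eqref{iter} by $\ell^k$ and letting $k\to\infty$, we get
\[
\delta_{m,e}-2\beta m\ge2(\sigma-\beta)(m-1).
\]
If $\sigma<\beta$, then (b) gives $m\ge1$ and $e$ with $\delta_{m,e}-2\beta m\le2(\sigma-\beta)m$, a contradiction. So $\sigma=\beta$, and the displayed inequality is the claim.
\end{proof}

\begin{thm}\label{rigid}
Let $g\in\CC[t][x]$ be admissible and $m\ge1$. Then $\delta_m(g)\ge2\beta m$. If equality holds, then $\dim V_m^{2\beta m}(g)=1$, and $g(x_0+tx)\equiv0\bmod t^d$ for some $x_0\in\CC^n$.
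\end{thm}

\begin{proof}
Replace $t$ by $u$, and let $\Delta$ be the normalised resultant of the partial derivatives of the leading form. The substitution $(x,u)\mapsto(x\circ u,u)$ identifies $Z_m(g)\times\{\ord u=1\}$ with $Z_{m,1}$. It changes $w$ by a unit, so it respects $G$. Thus Proposition~\ref{van} with $e=1$ gives the inequality.

Suppose that equality holds. The inequality for $g'$ forces equality in \eqref{gain}, so $\delta_m(g^+)\le2\beta m$. Since $d\ge3$, Lemma~\ref{half}(4) gives $m\ge d$. If $m>d$, then Lemma~\ref{half}(3) shows that equality also holds for $g$ at level $m-d$. Repeating this, we find equality at level $d$, that is, $V^{2n}_d(g)\ne0$.

The polynomial $g\bmod t$ has finitely many critical points $x_0$. By Lemma~\ref{half}(2) and \eqref{les}, $\dim V_d^{2n}(g)$ is the number of those with $g(x_0+tx)\equiv0\bmod t^d$. So there is such an $x_0$. Then $g(x_0+x)=g_1^+$ for an admissible $g_1$, and $x_0$ is the only critical point. The statement on the dimension follows for $m=d$, and for $m>d$ by induction from Lemma~\ref{half}(3).
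\end{proof}

\begin{cor}\label{curve}
Let $p$ be any prime, and let $(g,\Delta)$ be an admissible pair with coefficients in $\ZZ_p$. There is a $C$ such that for all $m,e\ge1$,
\[
p^e\big|\vol Z_{m,e}-p^{-1}\vol Z_{m-1,e}\big|\le Cp^{-\beta m}.
\]
\end{cor}

\begin{proof}
Choose $\ell\equiv1\bmod d$ with $\ell\ne p$. Over $\CC[[t]]$, project $Z_{m,e}$ to the irreducible variety of jets $u$ of order $e$, and apply Theorem~\ref{rigid} to the fibres. The Leray spectral sequence shows that $V^{2\beta m}_{m,e}(\CC[[t]])$ is dual to the top cohomology of a sheaf with stalks of dimension at most one. So it has dimension at most one. This also holds for $m=0$.

Now use Theorem~\ref{T} in the arithmetic case. Let $\chi(\gamma)=i-2\beta m$, where $\omega(\gamma)=(m,e,i)$. By (b), we have $\chi\ge0$ on $\Gamma$, and an element with $\chi=0$ is determined by $(m,e)$. Write any $\gamma$ as an element with $\chi=0$ plus a combination of the generators $\gamma_j$ with $\chi(\gamma_j)>0$. Then $\gamma$ is determined by $(m,e)$ and this combination. So the sum of $p^{-\chi(\gamma)/2}$ over all $\gamma$ with given $(m,e)$ is at most $\prod_j(1-p^{-\chi(\gamma_j)/2})^{-1}$. We conclude by (a) and \eqref{count}.
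\end{proof}

\section{Proof of the Main Theorems \ref{A} and \ref{B}}\label{s5}

We allow $f\in\ZZ_p[x]$ of degree at most $d$, and identify $f$ with its vector of coefficients. Let $\Disc f$ be the resultant of the partial derivatives of $f_d$. We first prove the non-singular case.

\begin{prop}\label{smooth}
Fix $n\ge1$ and $d\ge2$.
\begin{enumerate}
\item For every prime $p$ and every $c\ge0$ there is a $C$ such that $|E_{m,p}(f)|\le Cp^{-mn/d}$ whenever $m\ge1$ and $\ord\Disc f\le c$.
\item If $p$ is large in terms of $n$ and $d$, and $\ord\Disc f=0$, then $|E_{m,p}(f)|\le p^{-mn/d}$ for all $m\geq1$.
\end{enumerate}
\end{prop}

For $d=2$, Weyl differencing gives $|E_{m,p}(f)|^2\le p^{\ord\Disc f-mn}$. So we assume $d\ge3$. We put $g(x,x')=f(x)-f(x')$. It has $2n$ variables, so from now on $\beta=2n/d$. By orthogonality,
\begin{align*}
D_m(f)&:=\int_{\ZZ_p^\times}|E_{m,p}(yf)|^2\,dy=\vol Z_m(g)-p^{-1}\vol Z_{m-1}(g),\\
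D'_m(f)&:=p\int_{1+p\ZZ_p}|E_{m,p}(yf)|^2\,dy=\int_{Z_{m-1}(g)}\exp(2\pi iw/p)\,dx\,dx'.
\end{align*}

\subsection{Constructible functions}
We recall what we need about volumes of definable families. The references are \cite{D1,D2} for a fixed prime and \cite{Pas,CL} for large primes. We combine them with the fact that every Presburger set is a finite disjoint union of injective affine images of sets $\NN^k$ \cite{Cl1}.

\begin{enumerate}
\item[(C1)] There are $J,N\ge1$ with the following property. For all $f$ and $m$ there are $c_1,\ldots,c_J\in\QQ_p$ such that $\vol\{x\in\ZZ_p^n\mid f(x)\equiv c\bmod p^m\}$ depends only on the classes of the $c-c_j$ modulo $1+p^N\ZZ_p$. For large $p$ one can take $N=1$ and $J$ independent of $p$.
\item[(C2)] Let $\cK$ be a definable set of polynomials, and let $\varphi$ be $p^{\beta m}D_m(f)$ or $p^{\beta m}D'_m(f)$. Then $\cK\times\ZZ_{\ge1}$ is a finite union of definable pieces, each with a definable surjection $\nu$ onto some $\NN^k$. On each piece $m$ is an affine function of $\nu$, and $\varphi$ is a $\CC$-linear combination of terms $\nu^bp^{\lambda\cdot\nu}$ with $b\in\NN^k$ and $\lambda\in\QQ^k$. If $\cK$ is defined uniformly in $p$, then for large $p$ these affine functions and exponents come from a finite list independent of $p$.
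\item[(C3)] In the uniform situation and for large $p$, the function $D'_m$ takes the same values on $\cK$ over $\QQ_p$ as over $\FF_p((t))$.
\end{enumerate}

\begin{lem}\label{sup}
For fixed $p$ we have $|E_{m,p}(f)|^2\le Jp^ND_m(f)$. For large $p$ we have $|E_{m,p}(f)|^2\le JD'_m(f)$.
\end{lem}

\begin{proof}
Assign each $c$ to the first of its nearest centres $c_j$. This writes the function in (C1) as $\sum_j\rho_j(c-c_j)$, where each $\rho_j$ is invariant under $1+p^N\ZZ_p$. Take Fourier transforms. On $1+p^N\ZZ_p$, the function $y\mapsto E_{m,p}(yf)$ is then a linear combination of at most $J$ additive characters. Orthogonality and the Cauchy--Schwarz inequality give the result.
\end{proof}

\begin{lem}\label{rec}
Fix a finite set of exponents $(b,\lambda)$. There are $C$ and $\nu_0$, independent of $p$, such that every $\varphi=\sum c_{b,\lambda}\nu^bp^{\lambda\cdot\nu}$ which is bounded on each coordinate-parallel ray of $\NN^k$ satisfies
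\[
\sup|\varphi|\le C\max_{\nu\in[0,\nu_0]^k\cap\NN^k}|\varphi(\nu)|.
\]
\end{lem}

\begin{proof}
Treating one coordinate at a time, we may assume that $k=1$. Then only constants and terms with $\lambda<0$ occur. So $\sum\varphi(\nu)T^\nu=P(T)/((1-T)Q(T))$, where $Q=\prod_{\lambda<0}(1-p^\lambda T)^{1+\max b}$ and $\deg P\le\nu_0:=\deg Q$. The coefficients of $P$ are bounded in terms of $\varphi(0),\ldots,\varphi(\nu_0)$. The coefficients of $1/Q$ are non-negative, and their sum is bounded independently of $p$.
\end{proof}

\subsection{A fixed prime}

\begin{proof}[Proof of Proposition \ref{smooth}(1)]
The set $\cK=\{\ord\Disc f\le c\}$ is compact. By Lemmas~\ref{sup} and \ref{rec}, it suffices to bound $\varphi=p^{\beta m}D_m(f)$ on each ray of each piece in (C2). This is trivial if $m$ is constant on the ray. Otherwise, by the form of $\varphi$, it suffices to bound it on an arithmetic progression of the ray.

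Consider the semi-algebraic set of pairs $(f,v)\in\cK\times(\ZZ_p\setminus\{0\})$ such that, for the appropriate $m$, the pair $(f,m)$ lies in the piece above the $(\ord v)$-th point of the ray. By compactness its closure contains a point $(f_0,0)$ with $f_0\in\cK$. The curve selection lemma \cite{DD} gives an analytic arc $(f_u,v(u))$ through this point, lying in the set for small $u\neq0$.

After rescaling $u$, the arc has coefficients in $\ZZ_p$, and $\ord v(u)$ is an increasing affine function of $e=\ord u$. Then $m=m(e)$ is affine in $e$, and $D_{m(e)}(f_u)$ depends only on $e$. Now $D_m(f)$ depends only on $f$ modulo $p^m$. So for $e\ge1$ we may truncate $f_u$ at a high order in $u$, and assume that $f_u\in\ZZ_p[x,u]$. After a further rescaling, $\Delta=\Disc f_u/\Disc f_0$ lies in $\ZZ_p[u]$.

The pair $(f_u(x)-f_u(x'),\Delta)$ is admissible. Integrating over $\ord u=e$ and using Corollary~\ref{curve}, we get $(1-p^{-1})D_{m(e)}(f_u)\le Cp^{-\beta m(e)}$, as required.
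\end{proof}

\subsection{Large primes}
Call $f$ \emph{conical} if $f(x_0+tx)$ is constant modulo $t^d$ for some integral $x_0$, where $t$ is the uniformiser. Let $\cK$ be the set of non-conical $f$ with $\ord\Disc f=0$. It is definable uniformly in $p$. Put $\eta=1/(2d)$.

\begin{lem}\label{fixedm}
For each $m\ge1$ there is a $C_m$ such that $D'_m(f)\le C_mp^{-\beta m-\eta}$ for all large $p$ and all $f\in\cK$.
\end{lem}

\begin{proof}
By (C3) we may work over $\FF_p[[t]]$. The polynomial $f$ stays non-conical over $\FF[[t]]$, because $x_0\bmod t$ would be the only critical point of $f\bmod t$, hence rational.

The groups $V^i_m(g)$ are dual to the stalks of constructible sheaves on a jet scheme of the space of coefficients over $\ZZ[1/\ell]$. So their dimensions are bounded, and Theorem~\ref{rigid} for this $m$ remains true in large characteristic. Thus $V^i_m(g)=0$ for $i<2\beta m+1/d$.

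For $q=p^k$ and $y\in\FF_q^\times$, let $\phi_q(y)\ge0$ be $D'_m(yf)$, computed over $\FF_q[[t]]$. By \eqref{count},
\begin{equation}\label{avg}
q^{-1}\sum_y\phi_q(y)=O(q^{-\beta m-\eta}).
\end{equation}
Up to normalisation, $\phi_q$ is the trace function of the Fourier transform of $Rw_!\overline\QQ_\ell$, where $w:Z_{m-1}(g)\to\Af^1$. For large $p$, the cohomology sheaves of $Rw_!\overline\QQ_\ell$ are tame, with bounded ranks and numbers of singularities \cite[\S4.7]{Ka}. So the cohomology sheaves of the Fourier transform are lisse on $\mathbb G_m$, of bounded total rank \cite{La}.

By \cite{De}, we can write $\phi_q$ as an integer combination of trace functions of distinct irreducible pure lisse sheaves. If it is non-zero, let $2h$ be the largest weight that occurs. Then $\phi_q\le C_mq^h$. By the orthogonality relations for pure sheaves,
\[
\limsup_{k\to\infty}\ q^{-1-2h}\sum_y\phi_q(y)^2>0 .
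\]
Since $\phi_q^2\le C_mq^h\phi_q$, the estimate \eqref{avg} forces $h\le-\beta m-\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}(2)]
For each $p$, the function $p^{\beta m}D'_m(f)$ is bounded on $\cK\times\ZZ_{\ge1}$, by part (1). By (C2) and Lemma~\ref{rec}, its supremum is at most $C$ times its supremum for $m\le m_0$, where $C$ and $m_0$ do not depend on $p$. Lemmas~\ref{sup} and \ref{fixedm} now give
\[
|E_{m,p}(f)|^2\le C'p^{-\eta}p^{-\beta m}\le p^{-2mn/d}
\]
for all large $p$, all $m\ge1$ and all $f\in\cK$.

If $f$ is conical, we use induction on $m$. For $m=1$, Deligne's bound $(d-1)^np^{-n/2}$ from \cite{De} suffices. For $m\ge2$, only the class of $x_0$ modulo $p$ contributes to the sum. Hence $|E_{m,p}(f)|=p^{-n}$ for $2\le m\le d$. For $m>d$ we get $|E_{m,p}(f)|=p^{-n}|E_{m-d,p}(f_1)|$, where $f_1=p^{-d}(f(x_0+px)-f(x_0))$ has the same leading form as $f$.
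\end{proof}

\begin{proof}[Proof of the Main Theorems \ref{A} and \ref{B}]
Suppose that the critical locus of $f_d$ has codimension at least $r\ge1$, over a field of characteristic $0$ or greater than $d$. By Bertini's theorem, $f_d$ is non-singular on a general subspace of dimension $r$. If this subspace is $\{x''=0\}$, where $x=(x',x'')$, then for each fixed $x''$ the polynomial $f(\cdot,x'')$ has leading form $f_d(x',0)$. So Proposition~\ref{smooth} applies to the sum over $x'$, uniformly in $x''$.

Let $p$ be large in terms of $n$ and $d$, and take $r=n-s_p$; there is nothing to prove if $r=0$. The good changes of coordinates modulo $p$ are given by the non-vanishing of a non-zero polynomial of bounded degree. So one exists in $\mathrm{GL}_n(\FF_p)$. Proposition~\ref{smooth}(2) gives $|E_{m,p}(f)|\le p^{-m(n-s_p)/d}$.

Now fix any $p$. Take a compact set of polynomials for which the critical locus of $f_d$ over $\overline\QQ_p$ has codimension at least $r$. Near each of them, a single change of coordinates in $\mathrm{GL}_n(\ZZ_p)$ makes $\ord\Disc f_d(x',0)$ bounded. So Proposition~\ref{smooth}(1) gives $|E_{m,p}(f)|\le Cp^{-mr/d}$ on the whole set.

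We apply this to the compact sets $\{s_p\le n-r\}$ for the finitely many small primes. They qualify, by semicontinuity of dimension. This proves the first bound of the Main Theorem~\ref{A}. The second follows from
\[
E^y_{m,p}(f)=p^{-n}\sum_{v\in\{1,\ldots,p\}^n}\exp(-2\pi i\,v\cdot y/p)\,E_{m,p}(f+p^{m-1}v\cdot x).
\]

For the Main Theorem~\ref{B}, the Chinese remainder theorem writes $E_N(bf)$ as a product of sums $E_{m,p}(b_pf)$ with $b_p\in\ZZ_p^\times$. For the primes with $s_p=s$ we use the Main Theorem~\ref{A}. The product of their constants is bounded in terms of $n$ and $d$, because those with $p>p_0$ equal $1$. For the finitely many other primes we use the compact set of all polynomials with leading form in $\ZZ_p^\times f_d$, with $r=n-s$.
\end{proof}

\end{document}
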